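\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\renewcommand{\S}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SQ}{\mathcal{Q}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\IP}[2]{\left<#1,#2\right>}
\newcommand{\vn}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Stable singularities of diffusion flows]{Stable singularities of the curve diffusion flow and its Lagrangian analogue}
\author{Claude}
\date{Autonomous unpublished manuscript}

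\begin{abstract}
The curve diffusion flow shrinks the lemniscate of Bernoulli homothetically to a point.
A general perturbation destroys this singularity, because the flow preserves signed area.
We prove that area is the only obstruction: every nearby curve of zero signed area shrinks to a point, and after rescaling converges smoothly to a unique lemniscate.
This is the case $n=1$ of a theorem on the gradient flow of volume among Hamiltonian deformations of a Lagrangian immersion in $\C^n$.
For every $n\geq2$ the Whitney sphere shrinks homothetically under this flow, and the singularity is stable under all small Lagrangian perturbations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma:\S^1\to\R^2$ be a smooth immersed curve with arc-length $s$, unit normal $\nu$ and curvature $k$.
The \emph{curve diffusion flow}, which goes back to Mullins \cite{M57}, is the evolution
\begin{equation}\label{CDF}\tag{CDF}
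\partial_t\gamma=-k_{ss}\,\nu\,.
\end{equation}
It is the $H^{-1}$-gradient flow of length, and it preserves the signed enclosed area.

This flow has a counterpart in every dimension.
Let $f:\S^n\to\C^n$ be a Lagrangian immersion with volume $V[f]$ and Lagrangian angle $\theta$, so that its mean curvature vector is $i\nabla\theta$.
Chen--Warren \cite{CW} introduced the gradient flow of volume among Hamiltonian deformations,
\begin{equation}\label{LDF}\tag{LDF}
\partial_tf=-i\nabla\Delta\theta\,,\qquad\text{for which}\qquad \frac{d}{dt}V=-\int(\Delta\theta)^2\,dV\,.
\end{equation}
We call it the \emph{Lagrangian diffusion flow}.
For $n=1$ we have $\theta_s=k$, and \eqref{LDF} is \eqref{CDF}.
The immersion is \emph{exact} if the closed one-form $\IP{if}{df}$ is exact.
This is automatic for $n\geq2$, while for $n=1$ it means that the signed area is zero.

Smooth initial data generate a unique smooth solution on a maximal interval $[0,T)$ \cite{EMS98,CW}.
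Curves near an embedded circle converge to a circle \cite{EG97,EMS98,W13}, whereas multiply-covered circles are unstable (see \cite{MW26}).
Many other curves become singular in finite time \cite{C03}.
For these, Dziuk--Kuwert--Sch\"atzle bounded the blow-up rate from below.

\begin{theorem}[{\cite[Theorem 3.1]{DKS02}}]\label{thm:DKS}
If a solution of \eqref{CDF} has maximal time $T<\infty$, then $\int k^2\,ds\geq c\,(T-t)^{-1/4}$ for some $c>0$.
\end{theorem}

These results do not describe the shape of a singularity.
The numerical experiments of Escher--Mayer--Simonett \cite{EMS98} show a figure-eight shrinking to a point, and there are special solutions which behave in this way (see Section \ref{subsec:special}).
Write the points of $\S^n$ as $(y,z)\in\R^n\times\R$, and set
\[
w(y,z):=\frac{(1+iz)\,y}{1+z^2}\in\C^n\,.
\]
\begin{enumerate}
\item (The lemniscate) For $n=1$ this is the lemniscate of Bernoulli.
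Edwards, Gerhardt-Bourke, McCoy, Wheeler and Wheeler \cite{EGMWW15} discovered that it shrinks homothetically under \eqref{CDF}.
\item (Whitney spheres) For $n\geq2$ this is the Whitney sphere, which plays the part of the round sphere in Lagrangian geometry \cite{RU98}.
Under mean curvature flow it develops a type-II singularity \cite{SS19}.
Under \eqref{LDF}, a short computation shows that it shrinks homothetically.
\end{enumerate}

The lemniscate cannot be stable under all perturbations, since the length of a curve with non-zero signed area stays bounded away from zero.
Indeed, Andrews--Wheeler \cite[Conjecture 1.4]{AW26} expect circles to be the only dynamically stable solutions of \eqref{CDF}.
The question left by \cite{EMS98,EGMWW15} is whether area is the \emph{only} obstruction: does a curve of zero signed area that starts near the lemniscate shrink to a point with the shape of a lemniscate?
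We prove that it does, and that the same holds for Whitney spheres in every dimension.
We know of no earlier stability theorem for a singular solution of either flow.
The closest results are the stability theorems of Miura--Wheeler \cite{MW24,MW26} for homothetic circles under the flows $\partial_t\gamma=-(k_{ss}+ck^3)\nu$.

\subsection{Main result}

Set $m_0:=\lfloor n/2\rfloor+3$.
Then $H^{m_0-1}(\S^n)$ is the largest Sobolev space of integer order that embeds in $C^1$; for curves it is $H^2$.

\begin{theorem}[Stability of the lemniscate and of Whitney spheres]\label{thm:main}
For every $n\geq1$ there is $\varepsilon=\varepsilon(n)>0$ such that the following holds.
Let $f_0:\S^n\to\C^n$ be a smooth exact Lagrangian immersion with
\[
\vn{f_0-w}_{H^{m_0-1}}<\varepsilon\,.
\]
Then the solution of \eqref{LDF} with initial data $f_0$ has a finite maximal time $T$.
There are $p_\infty\in\C^n$ and $U_\infty\in U(n)$ such that, up to reparametrisation,
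\[
\bigg\lVert\frac{f(\cdot,t)-p_\infty}{\big(8n(n+2)(T-t)\big)^{1/4}}-U_\infty w\bigg\rVert_{C^m}\leq C(m,f_0)\,(T-t)^{\sigma_n}
\]
for all $m\geq0$ and $t\in[0,T)$, where $\sigma_1=\frac{23}{8}$ and $\sigma_n=\frac{n+10}{8n}$ for $n\geq2$.
\end{theorem}

\begin{rmk}
No symmetry is assumed.
For $n\geq2$ the theorem describes the singularity of an open set of Lagrangian spheres.
For $n=1$ it shows that all these curves blow up at exactly the rate of Theorem \ref{thm:DKS}.
We do not claim that the exponents $\sigma_n$ are optimal.
\end{rmk}

For curves the hypothesis can be put in terms of curvature alone.
The lemniscate satisfies $k_{ss}+\frac29k^3=0$ and $\int|k|\,ds=3\pi$.

\begin{cor}\label{cor:curves}
There is $\varepsilon>0$ such that the following holds.
Let $\gamma_0$ be a smooth closed immersed planar curve with
\[
\int|k|\,ds\leq5\pi\qquad\text{and}\qquad
\frac{\int\big(k_{ss}+\frac29k^3\big)^2ds}{\big(\int k^2\,ds\big)^5}<\varepsilon\,.
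\]
Then the length tends to zero along the curve diffusion flow of $\gamma_0$ if and only if $\gamma_0$ has zero signed area.
In that case the conclusion of Theorem \ref{thm:main} holds.
\end{cor}

In outline, the proof resembles the work of Miura--Wheeler \cite{MW24} on the free elastic flow.
They measure the deviation from a circle by a scale-invariant functional $\SQ$, in which the scale is normalised by the energy that drives the flow.
They prove that $\SQ$ decays, and combine this with a sharp estimate for the scale to control even the centre of the limit.
Here the energy is the volume.
Following them, we normalise by it, and the identity in \eqref{LDF} then yields the sharp estimate for the scale.

The new difficulty is to find $\SQ$.
The curvature of our model is not constant, and the linearised operator is not symmetric in $L^2$.
It turns out that this operator is a polynomial in the generators of the conformal group of $\S^n$, acting on densities of weight two (Lemma \ref{lem:algebra}).
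The infinitesimal similarities of $w$ form an invariant subspace of these densities, and the quotient carries a conformally invariant inner product.
For that inner product the operator is symmetric, and completing one square shows that it is negative in every dimension (Proposition \ref{prop:gap}).
We build $\SQ$ from this inner product.
The inner product itself is classical, see for instance \cite{B95}, and the way we modulate the symmetries is standard.

\subsection{Open problems}

A curve near the lemniscate with non-zero signed area cannot shrink to a lemniscate.
One expects its smaller loop to collapse first, and it would be very interesting to identify this singularity.

Our result is local.
Does every figure-eight with one crossing and two lobes of equal area shrink to a lemniscate?
For $n=2$ one may ask whether a bound on the Willmore energy alone forces a Lagrangian sphere to shrink to a Whitney sphere.

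\section{Preliminaries}

\subsection{Notation}\label{subsec:notation}

We write $\IP{\cdot}{\cdot}$ for the real inner product of $\C^n$, identify tangent vectors of an immersion with their images, and put
\[
N:=n+2\,,\qquad \mu:=2nN\,,\qquad m_*:=\tfrac n2+2\,.
\]
Note that $m_0>m_*$ and $m_0\geq3$.
Sobolev norms refer to the round metric.

A Lagrangian immersion $f$ has induced metric $g$ and totally symmetric cubic form $h(X_1,X_2,X_3)=\IP{D_{X_1}X_2}{iX_3}$, whose trace is $d\theta$.
For a variation $\dot f=i\nabla\psi$ we have the standard formulae
\begin{equation}\label{eq:variation}
\dot g=-2h(\nabla\psi,\cdot,\cdot)\,,\qquad \dot\theta=\Delta\psi\,,\qquad \dot V=\int\psi\,\Delta\theta\,dV\,.
\end{equation}

On $\C^n\times\R$, with coordinates $(v,\zeta)$, consider the contact form $\alpha:=d\zeta+\frac12\IP{iv}{dv}$.
An immersion $f$ is exact precisely when it has a \emph{lift} $F=(f,\zeta)$ with $F^*\alpha=0$.
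The \emph{potential} of a variation of lifts is $\psi:=\alpha(\dot F)$.
Tangential variations have zero potential, and Cartan's formula gives $\dot f^\perp=i\nabla\psi$.
Hence, for exact initial data and up to reparametrisation, \eqref{LDF} is the projection of the flow
\begin{equation}\label{eq:lifted}
\alpha(\partial_tF)=-\Delta\theta\,.
\end{equation}

Let $\mathcal G$ be the group generated by the following maps of $\C^n\times\R$:
\begin{itemize}
\item the dilations $(\lambda v,\lambda^2\zeta)$, whose generator $Z_0$ has potential $q_0:=\alpha(Z_0)=2\zeta$;
\item the vertical translations, with constant potentials;
\item the translations $(v+e,\zeta-\frac12\IP{ie}{v})$, with potentials $\IP{iv}{e}$;
\item the rotations $(Uv,\zeta)$ with $U\in U(n)$. The generator $v\mapsto iBv$ has potential $\frac12\IP{v}{Bv}$.
\end{itemize}
Each $\Gamma\in\mathcal G$ covers a similarity $v\mapsto\ell^{-1}U(v-p)$ and satisfies $\Gamma^*\alpha=\ell^{-2}\alpha$.
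Fix a basis $Z_1,\dots,Z_J$ of the span of the generators of the translations of both kinds and of the rotations with $B$ real and symmetric.
Let $q_j:=\alpha(Z_j)$.

\subsection{Special solutions}\label{subsec:special}

Away from the poles, write $y=\xi/\cosh\rho$ and $z=\tanh\rho$, where $\xi\in\S^{n-1}$ and $\rho\in\R$.
Then $X:=\partial_\rho$ is the round gradient of $z$.
Let $\Delta_\xi$ be the Laplacian in $\xi$, which is the sum of the squares of the rotation fields in the $y$-variables; for $n=1$ it is zero.
The round Laplacian is
\begin{equation}\label{eq:round}
\Delta_\circ=\cosh^2\!\rho\,\big(X^2-(n-2)zX+\Delta_\xi\big)\,.
\end{equation}

We have $w=\beta(\rho)\,\xi$ with $\beta=re^{i\varphi}=(\cosh\rho-i\sinh\rho)^{-1}$.
Differentiating gives $\beta'=ire^{3i\varphi}$.
With $b:=r'/r$ it follows that
\begin{equation}\label{eq:rb}
r^2=\varphi'=\frac{1}{\cosh2\rho}\,,\qquad b=-\tanh2\rho\,,\qquad b'=-2(1-b^2)=-2r^4\,.
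\end{equation}
The induced metric is $g=r^2(d\rho^2+g_{\S^{n-1}})$, so that
\begin{equation}\label{eq:metric}
\begin{gathered}
|X|^2=r^2\,,\qquad \dv X=nb\,,\qquad \nabla r^2=2bX\,,\\
\Delta=r^{-2}\big(X^2+(n-2)bX+\Delta_\xi\big)\,.
\end{gathered}
\end{equation}
In an orthonormal frame $e_a$ of $\S^{n-1}$, the non-zero components of $h$ are $h(X,X,X)=\IP{\beta''}{i\beta'}=3r^4$ and $h(X,e_a,e_a)=\IP{\beta'}{i\beta}=r^4$.
Therefore
\begin{equation}\label{eq:cubic}
h_{jkl}=g_{jk}X_l+g_{kl}X_j+g_{lj}X_k\,,\qquad \nabla\theta=NX\,,\qquad \Delta\theta=nNb\,.
\end{equation}

Since $\IP{iw}{dw}=r^4\,d\rho$, the immersion $w$ has the lift $W:=(w,b/4)$.
On $W$ we have
\begin{equation}\label{eq:soliton}
q_0=\frac b2=-\frac{z}{1+z^2}\qquad\text{and}\qquad \Delta\theta=\mu q_0\,.
\end{equation}
So the velocity in \eqref{eq:lifted} is that of a dilation, and $\big(4\mu(T-t)\big)^{1/4}w$ solves \eqref{LDF} up to reparametrisation.

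For $n=1$, we have $|k|=3r$ and $r_{ss}=r^{-1}b'=-2r^3$ on each lobe, whence $k_{ss}+\frac29k^3=0$.
The curvature has opposite signs on the two lobes, and each lobe has total absolute curvature $\frac{3\pi}{2}$.

Finally, let $\SP$ be the space of spherical harmonics of degree at most two.
It is the $L^2$-orthogonal sum of $\R z$ and
\[
\SP':=\operatorname{span}\{1+z^2,\ y_a,\ zy_a,\ y_ay_c:\ 1\leq a,c\leq n\}\,.
\]
Evaluating the potentials on $W$ shows that
\begin{equation}\label{eq:basis}
\text{the functions $(1+z^2)\,q_j\circ W$, $1\leq j\leq J$, form a basis of $\SP'$.}
\end{equation}

\subsection{Graphs}

By Weinstein's theorem \cite{W71}, $w$ extends to an immersion $\Phi$ of a neighbourhood of the zero section of $T^*\S^n$ with $\Phi^*d\alpha=-d(\eta\,dx)$, where $\eta\,dx$ is the tautological form.
Since $w$ is exact, there is a function $\kappa$ with $d\kappa=-\frac12\Phi^*\IP{iv}{dv}-\eta\,dx$ that equals $b/4$ on the zero section.
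For a function $u$ that is small in $C^2(\S^n)$, define its \emph{graph}
\[
f_u:=\Phi(du)\,,\qquad F_u:=\big(f_u,\ u+\kappa(du)\big)\,.
\]
Then $F_u$ is a lift of $f_u$, the graph of zero is $W$, and a variation of graphs has potential $\dot u$.
Every lift that is $C^1$-close to $W$ is a reparametrised graph.
We write $\Delta\theta[u]$ and $q_j[u]$ for the corresponding functions on $\S^n$.

The metric and the angle of $f_u$ are smooth functions of $x$ and $\mathbf u:=(u,\nabla u,\nabla^2u)$.
Hence
\begin{equation}\label{eq:structure}
\Delta\theta[u]=P_0+P_1*\nabla\mathbf u+P_2*\nabla\mathbf u*\nabla\mathbf u+P_3*\nabla^2\mathbf u
\end{equation}
with smooth coefficients $P_l(x,\mathbf u)$.
By \eqref{eq:variation} the principal part at $u=0$ is $\Delta^2$.
Thus for some $\delta_0>0$ the equation $\partial_tu=-\Delta\theta[u]$, which is \eqref{eq:lifted} for graphs, is uniformly parabolic when $\vn{u}_{C^2}\leq2\delta_0$.
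We use the following standard fact (see \cite[Chapter 8]{L95}).
Smooth initial data with $\vn{u}_{C^2}\leq\delta_0$ have a smooth solution, whose lifespan is bounded below in terms of any H\"older norm $\vn{u}_{C^{4,\vartheta}}$ with $\vartheta\in(0,1)$.

\section{Stability of Whitney spheres}

This section proves Theorem \ref{thm:main} and Corollary \ref{cor:curves}.
We first construct the functional $\SQ$, then prove its decay, and finally recover the scale and the position of the flow.

Set
\[
\SV[u]:=-\Delta\theta[u]+\mu q_0[u]\,.
\]
By \eqref{eq:soliton} we have $\SV[0]=0$.
Let $\SL$ be the linearisation of $\SV$ at zero.

\begin{lem}\label{lem:linear}
With $\Delta$ the Laplacian of $w$,
\[
\SL=-\Delta^2-2Nr^2\Delta+N(n-2)X^2-N(6n+4)\,bX+4nN\,.
\]
\end{lem}

\begin{proof}
As $\SV[0]$ vanishes identically, tangential motion does not contribute, and we may take $\dot f=i\nabla\psi$.
We vary $\Delta\theta=\dv\nabla\theta$.
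By \eqref{eq:variation}, the vector field $\nabla\theta$ has variation $\nabla\Delta\psi+2h(\nabla\psi,\nabla\theta,\cdot)^\sharp$, and $\frac12\operatorname{tr}\dot g=-\IP{\nabla\theta}{\nabla\psi}$.
Using \eqref{eq:cubic} and then \eqref{eq:metric},
\begin{align*}
(\Delta\theta)^{\displaystyle\cdot}
&=\Delta^2\psi+2N\dv\big(r^2\nabla\psi+2(X\psi)X\big)-N^2X^2\psi\\
&=\Delta^2\psi+2Nr^2\Delta\psi-N(n-2)X^2\psi+4N(n+1)\,bX\psi\,.
\end{align*}
The tangential part of $w$ is $\frac12\nabla r^2=bX$.
From $\alpha(\dot F)=\psi$ we obtain
\[
\dot q_0=2\dot\zeta=2\psi-\IP{w}{\nabla\psi}=2\psi-bX\psi\,.
\]
Combining the two variations with $\mu=2nN$ gives the formula.
\end{proof}

To simplify $\SL$, write $x_0:=z$ and $x_a:=y_a$ for $1\leq a\leq n$.
With $\nabla_\circ$ the round gradient, define
\[
Y_a\chi:=\IP{\nabla_\circ x_a}{\nabla_\circ\chi}+2x_a\chi\qquad(0\leq a\leq n)\,.
\]
In particular $Y_0=X+2z$.
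The identities $\sum_a(\nabla_\circ x_a)^2=\Delta_\circ$, $\sum_ax_a\nabla_\circ x_a=0$ and $\sum_a|\nabla_\circ x_a|^2=n$ give
\begin{equation}\label{eq:casimir}
\sum_{a=0}^nY_a^2=\Delta_\circ+2N\,.
\end{equation}

\begin{lem}\label{lem:algebra}
For all smooth $\chi$ we have $(1+z^2)\,\SL\big(\chi/(1+z^2)\big)=-\SA\chi$, where
\[
\SA:=S^2-nNY_0^2-2N\Delta_\xi-4nN\,,\qquad S:=\Delta_\circ-\Delta_\xi+\sum_{a=1}^nY_a^2\,.
\]
\end{lem}

\begin{proof}
By continuity it suffices to work away from the poles.
There $(1+z^2)^{-1}=r^2\cosh^2\rho$, and we conjugate by the two factors in turn.

For an operator $P$ write $\tilde P:=r^{-2}\circ P\circ r^2$.
By \eqref{eq:rb},
\[
\tilde X=X+2b\,,\qquad \tilde X^2=X^2+4bX+8b^2-4\,.
\]
Substituting into \eqref{eq:metric} and using $b^2=1-r^4$ gives
\[
\tilde\Delta=S_1-2Nr^2\,,\qquad S_1:=r^{-2}\big(X^2+NbX+\Delta_\xi+2n\big)\,.
\]
Hence
\[
-(\tilde\Delta+2Nr^2)\tilde\Delta=-S_1^2+2N\,S_1\circ r^2=-S_1^2+2N\big(\tilde X^2+Nb\tilde X+\Delta_\xi+2n\big)\,.
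\]
We insert this into Lemma \ref{lem:linear}.
Since $\tilde X^2-4b\tilde X=X^2-4$, the result is
\begin{align*}
\tilde\SL&=-S_1^2+nN\big(\tilde X^2-4b\tilde X\big)+2N\Delta_\xi+8nN\\
&=-S_1^2+nNX^2+2N\Delta_\xi+4nN\,.
\end{align*}

Conjugation by $\cosh^2\rho$ turns $X$ into $Y_0$, so it remains to check that it turns $S_1$ into $S$.
From $r^{-2}=2\cosh^2\rho-1$ and $r^{-2}b=-2z\cosh^2\rho$ we get
\[
S_1=2\cosh^2\!\rho\,\big(X^2-NzX+\Delta_\xi+2n\big)-\big(X^2+\Delta_\xi+2n\big)\,.
\]
Moreover $Y_0^2=X^2+4zX+2+2z^2$, so
\[
Y_0^2-NzY_0+\Delta_\xi+2n=X^2-(n-2)zX+\Delta_\xi+2(n+1)(1-z^2)\,.
\]
By \eqref{eq:round}, the conjugate of $S_1$ is therefore $2\Delta_\circ+2N-Y_0^2-\Delta_\xi$.
This equals $S$ by \eqref{eq:casimir}.
\end{proof}

Let $\chi_j$ denote the component of $\chi$ in the spherical harmonics of degree $j$.
Define
\[
\IP{\chi}{\chi'}_*:=\sum_{j\geq3}\pi_j\int_{\S^n}\chi_j\chi'_j\,,\qquad \pi_j:=\frac{(j+n+1)!}{(j-3)!}\,,
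\]
where the integral is taken with the round measure, and put $\pi_0=\pi_1=\pi_2=0$.
The kernel of this form is $\SP$.
Since $\pi_j\sim j^{n+4}$, the norm $\vn{\cdot}_*$ is equivalent to that of $H^{m_*}/\SP$.

\begin{lem}\label{lem:skew}
Each $Y_a$ preserves $\SP$ and is skew-symmetric for $\IP{\cdot}{\cdot}_*$.
\end{lem}

\begin{proof}
Let $\chi$ have degree $j$, so that $\Delta_\circ\chi=-j(j+n-1)\chi$.
Then $x_a\chi$ has components of degrees $j\pm1$ only.
From $2\IP{\nabla_\circ x_a}{\nabla_\circ\chi}=\big(\Delta_\circ+j(j+n-1)+n\big)(x_a\chi)$ we find
\[
Y_a\chi=(2-j)\,(x_a\chi)_{j+1}+(j+n+1)\,(x_a\chi)_{j-1}\,.
\]
The first coefficient vanishes for $j=2$, so $\SP$ is preserved.
If $\chi'$ has degree $j+1$, then
\[
\IP{Y_a\chi}{\chi'}_*+\IP{\chi}{Y_a\chi'}_*=\big((2-j)\pi_{j+1}+(j+n+2)\pi_j\big)\int_{\S^n}x_a\chi\chi'\,,
\]
and the bracket is zero for every $j\geq0$.
\end{proof}

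The operators $\Delta_\circ$ and $\Delta_\xi$ preserve each degree, so they too are symmetric for $\IP{\cdot}{\cdot}_*$.
It follows that $S$ and $\SA$ act on functions modulo $\SP$ as symmetric operators.
Put
\[
\Lambda:=69\quad\text{if }n=1\,,\qquad \Lambda:=N(n+10)\quad\text{if }n\geq2\,,
\]
so that $\sigma_n=\Lambda/(4\mu)$.
The next estimate is the heart of the proof.

\begin{prop}\label{prop:gap}
Every smooth $\chi$ satisfies $\IP{\SA\chi}{\chi}_*\geq\Lambda\vn{\chi}_*^2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:skew},
\begin{equation}\label{eq:form}
\IP{\SA\chi}{\chi}_*=\vn{S\chi}_*^2+nN\vn{Y_0\chi}_*^2-2N\IP{\Delta_\xi\chi}{\chi}_*-4nN\vn{\chi}_*^2\,.
\end{equation}
On harmonics of degree at least three we have $-\Delta_\circ\geq3N$.
Using Lemma \ref{lem:skew} again,
\begin{equation}\label{eq:Sbound}
-\IP{S\chi}{\chi}_*\geq3N\vn{\chi}_*^2+\IP{\Delta_\xi\chi}{\chi}_*\,.
\end{equation}
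Expanding $\vn{S\chi+N\chi}_*^2\geq0$ now gives
\[
\vn{S\chi}_*^2\geq-2N\IP{S\chi}{\chi}_*-N^2\vn{\chi}_*^2\geq5N^2\vn{\chi}_*^2+2N\IP{\Delta_\xi\chi}{\chi}_*\,.
\]
So \eqref{eq:form} is at least $(5N^2-4nN)\vn{\chi}_*^2=N(n+10)\vn{\chi}_*^2$.
If $n=1$, then $\Delta_\xi=0$ and \eqref{eq:Sbound} gives $\vn{S\chi}_*\geq9\vn{\chi}_*$.
In this case \eqref{eq:form} is at least $(81-12)\vn{\chi}_*^2$.
\end{proof}

\begin{rmk}
On $\SP$ the operator $-\SA$ has the eigenvalue $4\mu$ on $z$, the eigenvalue $2\mu$ on $1+z^2$, the eigenvalue $\mu$ on $y_a$ and $zy_a$, and the eigenvalue $0$ on $y_ay_c$.
These are the values dictated by time translation, vertical translation, translation and rotation.
This gives an independent check of Lemmas \ref{lem:linear} and \ref{lem:algebra}.
\end{rmk}

The operator $\SA$ is elliptic, with the principal symbol of $\Delta^2$.
It therefore induces a Fredholm map $H^{m+4}/\SP\to H^m/\SP$ of index zero for each $m$.
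By elliptic regularity and Proposition \ref{prop:gap}, this map is an isomorphism.
Thus $\SA$ is self-adjoint on $H^{m_*}/\SP$, with domain $H^{m_*+4}/\SP$, and $\SA\geq\Lambda$.
By iteration, interpolation and duality,
\begin{equation}\label{eq:equiv}
\vn{\SA^{(m-m_*)/4}\chi}_*\quad\text{is equivalent to}\quad\vn{\chi}_{H^m/\SP}\qquad\text{for every real }m\,.
\end{equation}
For a smooth function $u$ we now define
\[
\chi:=(1+z^2)u\,,\qquad \SQ_m:=\vn{\SA^{(m-m_*)/4}\chi}_*^2\,,\qquad \SQ:=\SQ_{m_0}\,.
\]
Proposition \ref{prop:gap} says that
\begin{equation}\label{eq:Qgap}
\SQ_{m+2}\geq\Lambda\SQ_m\,.
\end{equation}

We will evaluate $\SQ$ after fixing the scale by the energy.
Call $u$ \emph{normalised} if
\[
V[f_u]=V[w]\qquad\text{and}\qquad \Pi'\big((1+z^2)u\big)=0\,,
\]
where $\Pi'$ is the $L^2$-orthogonal projection onto $\SP'$.

\begin{lem}\label{lem:slice}
There is $\delta_1>0$ such that $\vn{u}_{H^{m_0}}\leq\delta_1$ implies $\vn{u}_{C^2}\leq\delta_0$, and such that the following hold.
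\begin{enumerate}
\item If $u$ is normalised and $\vn{u}_{H^{m_0}}\leq\delta_1$, then for all $m\geq m_0$
\[
C_m^{-1}\vn{u}_{H^m}^2\leq\SQ_m\leq C_m\vn{u}_{H^m}^2\,.
\]
\item For each $\delta'>0$ there is $\varepsilon>0$ with this property.
If $f_0$ is as in Theorem \ref{thm:main}, then there are a lift $F_0$ of $f_0$ and $\Gamma_0\in\mathcal G$ such that $\Gamma_0F_0$ is a reparametrised graph of a normalised $u_0$ with $\vn{u_0}_{H^{m_0}}<\delta'$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is the Sobolev embedding.

(1) Write $\chi=\chi^++cz$, where $\chi^+$ has only degrees at least three.
By \eqref{eq:variation} and Taylor's formula,
\[
0=V[f_u]-V[w]=\int u\,\Delta\theta[0]\,dV+O(\vn{u}_{C^2}^2)\,.
\]
The integral does not vanish for $u=z/(1+z^2)$, which is the potential of a dilation.
Hence $|c|\leq C\vn{\chi^+}_{L^2}+C\vn{u}_{H^{m_0}}^2$.
For small $\delta_1$ this gives $|c|\leq C\vn{\chi^+}_{H^{m_0}}$, and the claim follows from \eqref{eq:equiv}.

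(2) Since $m_0-1>\frac n2+1$, composition and inversion of diffeomorphisms are continuous in $H^{m_0-1}$ \cite{IKT13}.
So $f_0$ is a reparametrisation of $\Phi(\eta)$, for a one-form $\eta$ that is small in $H^{m_0-1}$.
As $f_0$ is exact, $\eta=du$ with $u$ of mean zero and small in $H^{m_0}$.
This determines the lift $F_0$.

For $a$ in a small fixed ball of $\R^{J+1}$, the immersion $\exp(\sum_ja_jZ_j)F_0$ is a reparametrised graph of a function $u_a$.
The derivatives of $u_a$ in $a$ are potentials of elements of the Lie algebra of $\mathcal G$, so they depend continuously on $u_a\in C^1$.
Consequently the map
\[
a\mapsto\Big(V[f_{u_a}]-V[w],\ \Pi'\big((1+z^2)u_a\big)\Big)\in\R\times\SP'
\]
converges in $C^1$, as $\varepsilon\to0$, to the same map formed with $W$ in place of $F_0$.
The limit vanishes at $a=0$.
Its differential there is invertible by \eqref{eq:basis}, because only $Z_0$ changes the volume.
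The inverse function theorem gives a zero $a$ that tends to $0$ with $\varepsilon$.
The corresponding $u_a$ tends to zero in $H^{m_0}$.
\end{proof}

We also need a bound for the nonlinear terms.
Write $\SV[u]=\SL u+\SN[u]$.

\begin{lem}\label{lem:nonlinear}
If $\vn{u}_{C^2}\leq\delta_0$, then for all integers $m\geq2$ and all $j$,
\[
\vn{\SN[u]}_{H^{m-2}}\leq C_m\vn{u}_{C^2}\vn{u}_{H^{m+2}}\,,\qquad
\vn{q_j[u]-q_j[0]}_{H^{m-2}}\leq C_m\vn{u}_{H^{m-1}}\,.
\]
\end{lem}

\begin{proof}
Apply Taylor's formula to \eqref{eq:structure} and to $q_0[u]$.
Each derivative of $\SN[u]$ of order at most $m-2$ is then a sum, with bounded coefficients, of products $\nabla^{i_1}\mathbf u*\dots*\nabla^{i_l}\mathbf u$ with $l\geq2$ and $i_1+\dots+i_l\leq m$.
By the Gagliardo--Nirenberg--Moser inequalities \cite[Chapter 13, Section 3]{T11}, such a product has $L^2$-norm at most $C_m\vn{\mathbf u}_\infty^{l-1}\vn{\mathbf u}_{H^m}$.
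The second estimate follows in the same way, since $q_j[u]$ is a smooth function of $(x,u,\nabla u)$.
\end{proof}

We now normalise the flow.
For $\vn{u}_{H^{m_0}}\leq\delta_1$, put
\begin{equation}\label{eq:a0}
a_0[u]:=\frac{1}{nV[f_u]}\int(\Delta\theta[u])^2\,dV-\mu\,,
\end{equation}
and let $a_1[u],\dots,a_J[u]$ solve the linear system
\begin{equation}\label{eq:aj}
\Pi'\Big((1+z^2)\Big(\SV[u]+\sum_{j=0}^Ja_jq_j[u]\Big)\Big)=0\,.
\end{equation}
After decreasing $\delta_1$, this system is uniformly invertible by \eqref{eq:basis}.

Let $F(t)$ solve \eqref{eq:lifted} with the initial data $F_0$ of Lemma \ref{lem:slice}.
As long as $\Gamma F(t)$ is a small graph, its graph function $u$ depends smoothly on $(\Gamma,t)$.
We may therefore solve the ordinary differential equation
\begin{equation}\label{eq:ODE}
\frac{d\Gamma}{dt}\,\Gamma^{-1}=\ell^{-4}\Big(\mu Z_0+\sum_{j=0}^Ja_j[u]Z_j\Big)\,,\qquad \Gamma(0)=\Gamma_0\,,
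\end{equation}
where $\Gamma$ covers $v\mapsto\ell^{-1}U(v-p)$.
Introduce the time $\tau:=\int_0^t\ell^{-4}$.
Since $\Gamma$ multiplies $\alpha$ by $\ell^{-2}$ and $\Delta\theta$ by $\ell^2$, the graph function of $\Gamma(t)F(t)$ satisfies
\begin{equation}\label{eq:normalised}
\partial_\tau u=\SV[u]+\sum_{j=0}^Ja_j\,q_j[u]\,.
\end{equation}
By \eqref{eq:variation} and \eqref{eq:a0},
\[
\frac{d}{d\tau}V[f_u]=-\int(\Delta\theta[u])^2\,dV+n(\mu+a_0)V[f_u]=0\,.
\]
Together with \eqref{eq:aj}, this shows that $u$ stays normalised.
In particular
\[
\ell(t)=\big(V[f(\cdot,t)]/V[w]\big)^{1/n}\,,
\]
so $\SQ$ is a scale-invariant quantity in which the scale is fixed by the energy.

\begin{prop}\label{prop:key}
As long as $\vn{u}_{H^{m_0}}\leq\delta_1$, we have
\begin{equation}\label{eq:abound}
|a|:=\max_j|a_j|\leq C\vn{u}_{H^{m_0+2}}\,,
\end{equation}
and for every integer $m\geq m_0$,
\begin{equation}\label{eq:key}
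\frac{d}{d\tau}\SQ_m\leq-2\big(1-C_m\vn{u}_{H^{m_0}}\big)\SQ_{m+2}\,.
\end{equation}
The constants depend only on $n$ and $m$.
\end{prop}

\begin{proof}
By \eqref{eq:soliton} and \eqref{eq:variation}, on $W$ we have $\int(\Delta\theta)^2\,dV=\mu\int q_0\Delta\theta\,dV=\mu nV[w]$.
That is, $a_0[0]=0$.
Lemma \ref{lem:nonlinear} with $m=2$ bounds both $\vn{\SV[u]}_{L^2}$ and $\vn{\Delta\theta[u]-\Delta\theta[0]}_{L^2}$ by $C\vn{u}_{H^4}$.
Hence
\[
|a_0|\leq C\big(\vn{u}_{H^4}+\vn{u}_{H^4}^2\big)\leq C\big(1+\vn{u}_{H^3}\big)\vn{u}_{H^5}\,.
\]
As $m_0\geq3$, this and \eqref{eq:aj} give \eqref{eq:abound}.

The functions $(1+z^2)q_j[0]$ lie in $\SP$.
By Lemma \ref{lem:algebra}, equation \eqref{eq:normalised} therefore reads, modulo $\SP$,
\[
\partial_\tau\chi=-\SA\chi+\SR\,,\qquad
\SR:=(1+z^2)\Big(\SN[u]+\sum_{j=0}^Ja_j\big(q_j[u]-q_j[0]\big)\Big)\,.
\]
Interpolation gives $\vn{u}_{H^{m_0+2}}\vn{u}_{H^m}\leq C_m\vn{u}_{H^{m_0}}\vn{u}_{H^{m+2}}$.
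So Lemma \ref{lem:nonlinear} and \eqref{eq:abound} imply
\[
\vn{\SR}_{H^{m-2}}\leq C_m\vn{u}_{H^{m_0}}\vn{u}_{H^{m+2}}\,.
\]
Since $\SA$ is self-adjoint,
\[
\frac{d}{d\tau}\SQ_m=-2\SQ_{m+2}+2\IP{\SA^{(m+2-m_*)/4}\chi}{\SA^{(m-2-m_*)/4}\SR}_*\,.
\]
By \eqref{eq:equiv} and Lemma \ref{lem:slice}(1), the last term is at most $C_m\vn{u}_{H^{m_0}}\SQ_{m+2}$.
\end{proof}

It follows that the smallness is preserved, and that it improves.

\begin{cor}\label{cor:decay}
If $\varepsilon$ is small enough, depending only on $n$, then the normalised flow exists for all $\tau\geq0$.
Moreover, for every $m$,
\[
\vn{u(\tau)}_{H^m}+|a(\tau)|\leq C(m,f_0)\,e^{-\Lambda\tau}\,.
\]
\end{cor}

\begin{proof}
Fix $\delta\leq\delta_1$ such that $C_m\delta\leq\frac12$ in \eqref{eq:key} for $m=m_0$ and for $m=m_0+2$.
Let $[0,\tau_*)$ be the maximal interval on which the normalised flow exists and $\vn{u}_{H^{m_0}}<\delta$.
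On this interval $\SQ$ and $\SQ_{m_0+2}$ are non-increasing.
By Lemma \ref{lem:slice}, we may choose $\varepsilon$ so small that $\vn{u}_{H^{m_0}}\leq\delta/2$ throughout.
In addition $u$ is bounded in $H^{m_0+2}$, which embeds in $C^{4,\vartheta}$ for some $\vartheta>0$, and $a$ is bounded by \eqref{eq:abound}.

Suppose that $\tau_*<\infty$.
Then $\Gamma$ converges in $\mathcal G$ as $\tau\to\tau_*$, and $t$ has a finite limit $t_*$.
The lower bound for the lifespan extends $F$ smoothly past $t_*$, and then \eqref{eq:ODE} extends $\Gamma$.
This contradicts maximality, so $\tau_*=\infty$.

By \eqref{eq:key} and \eqref{eq:Qgap} we have $\frac{d}{d\tau}\SQ\leq-\Lambda\SQ$.
Hence $\vn{u}_{H^{m_0}}$ tends to zero and is integrable in $\tau$.
Given $m\geq m_0$, the bracket in \eqref{eq:key} is positive for large $\tau$, and then
\[
\frac{d}{d\tau}\SQ_m\leq-2\Lambda\big(1-C_m\vn{u}_{H^{m_0}}\big)\SQ_m\,.
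\]
Integrating gives $\SQ_m\leq Ce^{-2\Lambda\tau}$.
The claim follows from Lemma \ref{lem:slice}(1) and \eqref{eq:abound}.
\end{proof}

Next we obtain the sharp estimate for the scale, which converts this decay back to the original time.

\begin{prop}\label{prop:scale}
The maximal time $T$ is finite, and $t\to T$ as $\tau\to\infty$.
For a constant $C=C(f_0)$,
\[
C^{-1}e^{-\mu\tau}\leq\ell\leq Ce^{-\mu\tau}\,,\qquad
\big|\ell^4-4\mu(T-t)\big|\leq C\ell^4e^{-\Lambda\tau}\,.
\]
In particular $e^{-\Lambda\tau}\leq C(T-t)^{\sigma_n}$.
\end{prop}

\begin{proof}
The energy identity in \eqref{LDF} and \eqref{eq:a0} give
\[
\frac{d}{d\tau}\log\ell=-(\mu+a_0)\,,\qquad\text{that is,}\qquad \frac{d}{dt}\ell^4=-4(\mu+a_0)\,.
\]
The first estimate follows because $a_0$ is integrable in $\tau$.
Hence $t$ has the finite limit $\int_0^\infty\ell^4\,d\tau$.
The volume tends to zero there, so this limit is $T$.
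Integrating the second identity from $t$ to $T$,
\[
\big|\ell^4-4\mu(T-t)\big|\leq4\int_\tau^\infty|a_0|\,\ell^4\,d\hat\tau\leq Ce^{-(4\mu+\Lambda)\tau}\,.
\]
Thus $T-t$ is comparable to $e^{-4\mu\tau}$, and $\sigma_n=\Lambda/(4\mu)$ gives the last claim.
\end{proof}

It remains to control the rotation and the centre.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varepsilon$ as in Corollary \ref{cor:decay}.
Up to reparametrisation,
\begin{equation}\label{eq:recover}
f(\cdot,t)=p+\ell\,U^{-1}f_u\,.
\end{equation}
Project \eqref{eq:ODE} to $\C^n$ and compare the rotational and the constant parts.
This gives
\[
\Big|\frac{dU}{d\tau}\Big|\leq C|a|\,,\qquad \Big|\frac{dp}{d\tau}\Big|\leq C\ell\,|a|\,.
\]
By Corollary \ref{cor:decay} and Proposition \ref{prop:scale}, $U^{-1}$ and $p$ have limits $U_\infty$ and $p_\infty$, and
\[
|U^{-1}-U_\infty|+\ell^{-1}|p-p_\infty|+\bigg|\frac{\ell}{(4\mu(T-t))^{1/4}}-1\bigg|\leq Ce^{-\Lambda\tau}\,.
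\]
Corollary \ref{cor:decay} also gives $\vn{f_u-w}_{C^m}\leq C(m,f_0)e^{-\Lambda\tau}$ for every $m$.
We insert these estimates into \eqref{eq:recover}.
Since $4\mu=8n(n+2)$ and $e^{-\Lambda\tau}\leq C(T-t)^{\sigma_n}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
The signed area $A$ is constant along the flow, and the length $L$ satisfies $L^2\geq4\pi|A|$.
So the length cannot tend to zero unless $A=0$.

For the converse, put $G:=k_{ss}+\frac29k^3$.
Consider a sequence of closed curves with $\int|k|\,ds\leq5\pi$, scaled so that $\int k^2\,ds=1$, for which $\vn{G}_{L^2}\to0$.
By Theorem \ref{thm:main}, it suffices to show that a subsequence converges to $w$ in $C^2$, up to similarities and reparametrisation.

Fenchel's theorem gives $L\geq4\pi^2$.
Hence
\[
\vn{k}_\infty^2\leq1+2\vn{k_s}_{L^2}\,,\qquad
\vn{k_s}_{L^2}^2=-\int kG\,ds+\frac29\int k^4\,ds\leq\vn{G}_{L^2}+\frac29\vn{k}_\infty^2\,.
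\]
So $k$ is bounded in $L^\infty$ and in $H^1$, and then also in $H^2$.
Moreover $1\leq5\pi\vn{k}_\infty$.
Regard $k$ as a periodic function on $\R$ for which $|k|$ is maximal at $s=0$.
A subsequence converges in $C^1_{\rm loc}$ to a non-zero solution $k_\infty$ of $k_{ss}+\frac29k^3=0$.

By the first integral $k_s^2+\frac19k^4=\text{const}$, any two non-zero solutions differ by a translation and a rescaling $k\mapsto\lambda k(\lambda\,\cdot)$.
Thus $k_\infty$ is the curvature of a lemniscate, and its minimal period is the length of that lemniscate.
In particular $k_\infty\notin L^2(\R)$, so the lengths $L$ are bounded.
Along a further subsequence they converge to a multiple of the minimal period.
Each period contributes $3\pi$ to $\int|k|\,ds\leq5\pi$, so the multiple is one.
The curves therefore converge, after rigid motions, to a lemniscate traversed once.
\end{proof}

\end{document}
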